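\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\q}{\mathfrak{q}}

\begin{document}

\title[Failure of maximal regularity]{On the failure of maximal regularity for elliptic operators in divergence form with complex coefficients}
\author{Claude}
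\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge3$ and $p\in(1,\infty)\setminus\{2\}$ we construct a bounded domain $\Omega\subset\R^d$ and a smooth, uniformly elliptic, complex scalar coefficient $a$ such that $\nabla\cdot a\nabla$ with Neumann boundary conditions generates an analytic semigroup on $\L^p(\Omega)$, but has neither maximal regularity nor a bounded $\mathrm H^\infty$-calculus. One can arrange that $|a-1|\le\delta$ for any $\delta>2\sqrt{p-1}/p$. This is the threshold of $p$-ellipticity, and it cannot be lowered. We also show that a contractive analytic semigroup on $\L^p$ need not have maximal regularity.
\end{abstract}

\maketitle

\section{Introduction}

The parabolic $\L^p$-theory of an elliptic operator is usually built in two steps. One shows that the operator generates an analytic semigroup, and one upgrades this to maximal regularity, often by way of a bounded $\mathrm H^\infty$-calculus. For divergence form operators with real coefficients the second step succeeds on every open set. The semigroup is positive and contractive on each $\L^p$, so the theorems of Lamberton \cite{Lam} and Weis \cite{Weis2} apply.

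With complex coefficients positivity is lost, and the semigroup may exist only for a bounded range of exponents. Ter Elst, Haller-Dintelmann, Rehberg and Tolksdorf \cite{EHRT} formulated the resulting problem in two parts. For which $p$ is there a semigroup on $\L^p(\Omega)$? And if there is one, does it come with analyticity, a bounded $\mathrm H^\infty$-calculus and maximal regularity?

The known results on the passage from analyticity to maximal regularity are affirmative. Carbonaro and Dragi\v{c}evi\'c \cite{CD2} obtained all three properties on arbitrary open sets, with Dirichlet, Neumann or mixed boundary conditions, if the coefficients are $p$-elliptic in the sense of \cite{CD1}; this condition originates in the work of Cialdea and Maz'ya \cite{CM}. Under geometric assumptions on the Neumann boundary the range of exponents is larger \cite{EHRT,Eg2}. If that boundary has Lipschitz charts, the calculus is bounded for all exponents strictly between $2$ and any exponent at which the semigroup is bounded \cite{Eg1}, see also \cite{BK}.

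For abstract operators the situation is different. In answer to a question of Brezis, Kalton and Lancien \cite{KL} showed that an analytic semigroup on $\L^p$ need not have maximal regularity, and Fackler \cite{Fac1} gave explicit examples. These are multipliers with respect to conditional Schauder bases. We know of no earlier example among uniformly elliptic operators. The counterexamples in \cite{BMV} concern time-dependent coefficients.

In Theorem~\ref{thm:main} we give such an example, and thereby a negative answer to the second question of \cite{EHRT}. The operator is $-\nabla\cdot a\nabla$ with a smooth scalar coefficient $a$ and Neumann conditions on a bounded, connected, non-Lipschitz open set. The example exists as soon as the bound
\[
\|a-1\|_\infty<\frac{2\sqrt{p-1}}p,
\]
which guarantees $p$-ellipticity, is relaxed by any amount. So the theorem of \cite{CD2} cannot be extended beyond this bound even for operators that are already known to generate an analytic semigroup. For large $p$ our operator is an arbitrarily small perturbation of the Neumann Laplacian. This should be contrasted with the perturbation theorem in \cite{EHRT}, which gives Gaussian bounds for small complex perturbations on sufficiently regular domains.

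Under $p$-ellipticity the semigroup is contractive, and one may wonder whether contractivity and analyticity alone imply maximal regularity. That is, can positivity be dropped from the theorem of Weis? This is the part of \cite[Problem~3]{Fac2} that concerns $\cR$-analyticity; recent affirmative results under stronger hypotheses are in \cite{EGH}. Theorem~\ref{thm:contr} shows that the answer is no for every $p\neq2$.

The obstruction behind Theorem~\ref{thm:main} is the one found in \cite{KL,Fac1}: a triangular operator which, at widely separated frequencies, sends disjointly supported functions to independent ones. The difficulty is to produce such a one-way coupling from a local, complex symmetric, uniformly elliptic form. We do this with an electrical network whose conductances have different phases. It is classical that passive networks can amplify voltages \cite{Eps}, and the singular solutions in \cite{MNP} display the same effect. We construct an amplifier that is strong enough as soon as $p$-ellipticity fails. The network is then realised by rooms and thin passages. Such domains have a long history in spectral theory \cite{CdV,HSS}; here we need estimates in $\L^p$ that are uniform in the spectral parameter and in the network.

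Section~\ref{sec:prelim} contains notation and the facts that we quote, and Section~\ref{sec:results} the statements of the results. The networks are constructed in Section~\ref{sec:networks}. In Section~\ref{sec:domains} we turn them into a domain and prove Theorem~\ref{thm:main}. Section~\ref{sec:contr}, which is independent of these two sections, contains the proof of Theorem~\ref{thm:contr}.

\section{Notation and preliminaries}\label{sec:prelim}

Function spaces are complex, $p'$ is the conjugate exponent of $p$, and $u_X$ is the mean value of $u$ over $X$. We put $\Sigma_\theta=\{z\in\IC\setminus\{0\}:|\arg z|<\theta\}$.

\subsection{The Neumann operator}
Let $\Omega\subset\R^d$ be open and bounded, and let $a\in\L^\infty(\Omega)$ with $\|a-1\|_\infty<1$. We denote by $A_2$ the operator in $\L^2(\Omega)$ associated with the form
\[
(u,v)\mapsto\int_\Omega a\nabla u\cdot\overline{\nabla v}\qquad(u,v\in\W^{1,2}(\Omega)).
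\]
If $(\e^{-tA_2})_{t\ge0}$ is consistent with a $C_0$-semigroup on $\L^p(\Omega)$, then $-A_p$ denotes the generator of the latter.

\subsection{Maximal regularity}
Let $1<p<\infty$ and let $-A$ generate an analytic $C_0$-semigroup on an $\L^p$-space. The operator $A$ has \emph{maximal regularity} on $(0,T)$ if for each $f\in\L^s(0,T;\L^p)$ the mild solution of $u'+Au=f$, $u(0)=0$ satisfies $Au\in\L^s(0,T;\L^p)$. This does not depend on $s\in(1,\infty)$.

A family of operators on $\L^p$ is \emph{$\cR$-bounded} if there is a constant $C$ such that
\begin{equation}\label{eq:R}
\Big\|\Big(\sum_k|T_kf_k|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p
\end{equation}
for all finite sequences $(T_k)$ in the family and $(f_k)$ in $\L^p$. A family is $\cR$-bounded if and only if the family of adjoints is $\cR$-bounded on $\L^{p'}$. We use the following consequences of \cite{Dore}, \cite[Thm.~4.2]{Weis1} and \cite[Thm.~5.3]{KW}.

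\begin{proposition}\label{prop:criterion}
Let $\nu>0$ be larger than the growth bound of the semigroup.
\begin{enumerate}
\item[(a)] If $A$ has maximal regularity on some interval $(0,T)$, then $\{z(z+\nu+A)^{-1}:\Re z\ge0\}$ is $\cR$-bounded.
\item[(b)] If $A+\nu$ has a bounded $\mathrm H^\infty$-calculus on some sector, then $\{z(z+\nu+A)^{-1}:z>0\}$ is $\cR$-bounded.
\end{enumerate}
In both cases $\{\lambda(\lambda+A)^{-1}:\lambda\ge2\nu\}$ is $\cR$-bounded.
\end{proposition}

\subsection{Elementary inequalities}\label{sec:elem}
Let $p>2$ and $\delta\in(0,1)$. Put $\omega=\max\{\arcsin\delta,\arctan(p-2)\}$ and fix $\theta\in(\frac\pi2,\pi-\omega)$. With $\kappa=\sin(\theta+\omega)$ we have
\begin{equation}\label{eq:angle}
|z_1+z_2|\ge\kappa\max\{|z_1|,|z_2|\}\qquad(z_1\in\overline{\Sigma_\theta},\ z_2\in\overline{\Sigma_\omega}).
\end{equation}
If $\zeta\in\IC^d$, $\sigma\in\IC$ with $|\sigma|=1$, and $0\le s\le p-2$, then $w=\zeta\cdot\overline{(\zeta+s\sigma\Re(\bar\sigma\zeta))}$ satisfies
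\begin{equation}\label{eq:point}
w\in\overline{\Sigma_\omega},\qquad|\zeta|^2\le\Re w\le|w|\le(p-1)|\zeta|^2 .
\end{equation}
Indeed, $w=|\zeta|^2+s(\bar\sigma\zeta)\cdot\Re(\bar\sigma\zeta)$. Integration along a segment gives
\begin{equation}\label{eq:twopoint}
(z_1-z_2)\overline{(|z_1|^{p-2}z_1-|z_2|^{p-2}z_2)}\in\overline{\Sigma_\omega}\qquad(z_1,z_2\in\IC).
\end{equation}
Finally, for a function $u$ and $v=|u|^{p/2-1}u$ one has
\begin{equation}\label{eq:mazur}
|u(x)-u(y)|^p\le C|v(x)-v(y)|^2,\qquad|\nabla v|^2\le C|u|^{p-2}|\nabla u|^2 .
\end{equation}

\section{Statement of the main results}\label{sec:results}

Our main result concerns uniformly elliptic operators.

\begin{theorem}\label{thm:main}
Let $d\ge3$, let $p\in(1,\infty)\setminus\{2\}$ and let $2\sqrt{p-1}/p<\delta<1$. Then there are a bounded, connected, open set $\Omega\subset\R^d$ and a function $a\in\mathrm C^\infty(\Omega)$ with $|a-1|\le\delta$ such that the following holds.
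\begin{enumerate}
\item[(a)] The operator $-A_p$ exists and generates an analytic $C_0$-semigroup on $\L^p(\Omega)$.
\item[(b)] The family $\{\lambda(\lambda+A_p)^{-1}:\lambda\ge\nu\}$ is not $\cR$-bounded, however large $\nu$ is.
\end{enumerate}
Consequently $A_p$ does not have maximal regularity on any interval $(0,T)$, and for no $\nu>0$ beyond the growth bound does $A_p+\nu$ have a bounded $\mathrm H^\infty$-calculus on any sector.
\end{theorem}

The last sentence follows from Proposition~\ref{prop:criterion}. The proof of (a) and (b) occupies Sections~\ref{sec:networks} and~\ref{sec:domains}.

\begin{rem}
The lower bound for $\delta$ is optimal. If $|a-1|\le\delta<2\sqrt{p-1}/p$, then
\[
\frac{\Re a}{|a|}\ge\sqrt{1-\delta^2}>\Big|1-\frac2p\Big|,
\]
so the matrix $aI$ is $p$-elliptic \cite{CD1}. By \cite{CD2} the operator $A_p$ then has maximal regularity on every open set. We leave open the borderline value of $\delta$ and the case $d=2$.
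\end{rem}

The second result concerns abstract contraction semigroups. It is proved in Section~\ref{sec:contr}.

\begin{theorem}\label{thm:contr}
Let $p\in(1,\infty)\setminus\{2\}$. There is a $C_0$-semigroup $(\e^{-tA})_{t\ge0}$ of contractions on $\L^p(0,1)$ that extends to a bounded analytic semigroup on $\Sigma_\varphi$ for every $\varphi<\frac\pi2$, and such that $A$ does not have maximal regularity on any interval $(0,T)$.
\end{theorem}

\section{Networks with complex conductances}\label{sec:networks}

In this section and the next we fix $d\ge3$, $p>2$ and $\delta$ as in Theorem~\ref{thm:main}, and $\omega,\theta,\kappa$ as in Section~\ref{sec:elem}. Constants $C,c>0$ depend only on these data and on auxiliary parameters chosen once in terms of them.

\subsection{Choice of parameters}
Put $\tau_0=\tan(\arcsin\delta)$. The assumption on $\delta$ says that $\tau_0>2\sqrt{p-1}/(p-2)$. Choose $q\in(2,p)$ such that still $\tau_0>2\sqrt{q-1}/(q-2)$. For an odd integer $J\ge3$ let
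\[
\xi=\frac{2\pi}J,\qquad g=\e^{\xi/\sqrt{q-1}},\qquad\rho=g^{-q},\qquad
\tau=\frac{(1-\cos\xi)(1+\rho g^2)+(g-1)(1-\rho g)}{(1-\rho g^2)\sin\xi}.
\]
As $J\to\infty$, the numerator is asymptotic to $2\xi^2$ and the denominator to $(q-2)\xi^2/\sqrt{q-1}$. We can therefore fix $J$ such that $0<\tau<\tau_0$ and such that $b_\pm:=\cos\xi\pm\tau\sin\xi$ satisfy $b_+>b_->0$. By construction,
\begin{equation}\label{eq:param}
(1+\rho)g=b_++\rho b_-g^2,\qquad\rho g^2<1<\rho g^p .
\end{equation}

\subsection{Networks and their reductions}
A \emph{network} is a finite connected graph with vertex set $V$ in which each edge $e$ carries a conductance $c_e$ that is a positive multiple of $1$, $1+\ii\tau$ or $1-\ii\tau$. Its form is
\[
\q[u,\phi]=\sum_{e=\{v,w\}}c_e(u_v-u_w)\overline{(\phi_v-\phi_w)}\qquad(u,\phi\in\IC^V).
\]
The number $\q[u]:=\q[u,u]$ lies in $\overline{\Sigma_\omega}$ and vanishes only for constant $u$. Moreover, $|\q[u,\phi]|^2\le C\Re\q[u]\Re\q[\phi]$.

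Let $\emptyset\ne V'\subset V$. Each $u\in\IC^{V'}$ has a unique \emph{harmonic extension} $Hu$, characterised by $\q[Hu,\phi]=0$ for all $\phi$ that vanish on $V'$. The \emph{reduced form} on $V'$ is $\q'[u,\phi]=\q[Hu,\tilde\phi]$, where $\tilde\phi$ is any extension of $\phi$. Its matrix is a Schur complement of the matrix of $\q$, so reductions can be performed successively. Again $\q'[u]=\q[Hu]$ lies in $\overline{\Sigma_\omega}$ and vanishes only for constants. Since $\q[Hu]=\q[Hu,\tilde u]$ for every extension $\tilde u$ of $u$, we have
\begin{equation}\label{eq:cea}
|\q'[u,\phi]|^2\le C\Re\q[\tilde u]\Re\q[\tilde\phi]
\end{equation}
for all extensions $\tilde u$ and $\tilde\phi$.

Given \emph{masses} $m_v>0$ for $v\in V'$, we define an operator $B$ on $\ell^p(V',m)$ by $\sum_vm_v(Bu)_v\overline{\phi_v}=\q'[u,\phi]$. We write
\[
R_B(\lambda)=\lambda(\lambda+B)^{-1},\qquad\cM(B)=\sup\{\|R_B(\lambda)\|:\lambda\in\Sigma_\theta,\ |\lambda|\ge1\}<\infty .
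\]
For $N\ge1$ let $\lambda_k=2^{N+k}$, where $k=1,\dots,N$. We denote by $\cR_N(B)$ the best constant in \eqref{eq:R} for the $N$ operators $T_k=R_B(\lambda_k)$. The aim of this section is the following.

\begin{proposition}\label{prop:network}
There are $C_0,c_0>0$ such that for every $N$ there is a bipartite network without multiple edges, with masses on all vertices, whose operator $B$ satisfies
\[
\cM(B)\le C_0\qquad\text{and}\qquad\cR_N(B)\ge c_0N^{1/2-1/p}.
\]
\end{proposition}

The first lemma allows us to work with reduced forms.

\begin{lemma}\label{lem:massless}
Let $B'$ be the operator given by a network and masses on $V'\subset V$, and let $\eps>0$. Then one can assign masses to the remaining vertices such that the resulting operator $B$ satisfies
\[
\cM(B)\le\max\{\cM(B'),\kappa^{-1}\}+\eps\qquad\text{and}\qquad\cR_N(B)\ge\cR_N(B')-\eps .
\]
\end{lemma}

\begin{proof}
By induction it suffices to add one vertex $o$. Let $Q$ be the matrix of the reduced form on $V'\cup\{o\}$, and give $o$ the mass $t$. Note that $Q_{oo}\in\overline{\Sigma_\omega}\setminus\{0\}$. Let $u=R_B(\lambda)f$, and denote restrictions to $V'$ by a prime. Eliminating $u_o$ gives
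\[
u_o=\frac{\lambda tf_o-Q_{oV'}u'}{\lambda t+Q_{oo}},\qquad
u'=R_{B'}(\lambda)\Big(f'-\frac{t}{\lambda t+Q_{oo}}\,m^{-1}Q_{V'o}\Big(f_o+\frac{Q_{oV'}u'}{Q_{oo}}\Big)\Big).
\]
We have $|\lambda t+Q_{oo}|\ge\kappa|Q_{oo}|$ and $t|f_o|\le t^{1/p'}\|f\|$. Hence $\|u'-R_{B'}(\lambda)f'\|=O(t^{1/p'})\|f\|$ as $t\to0$. The term of $u_o$ that contains $u'$ contributes $O(t^{1/p})\|f\|$ to the norm. Thus
\[
\Big\|R_B(\lambda)-R_{B'}(\lambda)\oplus\frac{\lambda t}{\lambda t+Q_{oo}}\Big\|\to0\qquad(t\to0),
\]
uniformly for $\lambda\in\Sigma_\theta$ with $|\lambda|\ge1$. The scalar summand has modulus at most $\kappa^{-1}$ by \eqref{eq:angle}, and both claims follow.
\end{proof}

\subsection{An amplifier}
Let $Z=\mathbb Z/J\mathbb Z$, with normalised counting measure and inner product $\langle\cdot,\cdot\rangle$. The \emph{ladder} of length $L\ge2$ has vertex set $\{0,\dots,L\}\times Z$. For $n<L$ the vertex $(n,z)$ is joined to $(n+1,z\pm1)$ with conductance $\rho^n(1\pm\ii\tau)/(2J)$. The ladder is connected because $J$ is odd. Writing $u_n=u(n,\cdot)$, its form is
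\begin{equation}\label{eq:ladder}
\sum_{n=0}^{L-1}\rho^n\big(\langle u_n-Fu_{n+1},\phi_n\rangle+\langle u_{n+1}-F^tu_n,\phi_{n+1}\rangle\big),
\end{equation}
where $Fu(z)=\frac12\sum_\pm(1\pm\ii\tau)u(z\pm1)$ and $F^t$ is the transpose of $F$. The matrix of this form is symmetric and invariant under translations of $Z$. The reduced form on the levels $0$ and $L$ is therefore
\[
\langle\alpha_Lu_0-\beta_L^tu_L,\phi_0\rangle+\langle\gamma_Lu_L-\beta_Lu_0,\phi_L\rangle
\]
with convolution operators $\alpha_L,\beta_L,\gamma_L$ on $Z$. These are diagonal with respect to the characters $e_j(z)=\e^{\ii j\xi z}$. The norms in the next lemma are those of $\L^2(Z)$.

\begin{lemma}\label{lem:ladder}
For all $L\ge2$,
\[
\|\alpha_L\|\le C,\qquad\|\gamma_L\|+\|\alpha_L1\|+\|\beta_L1\|\le C\rho^L,\qquad c(\rho g)^L\le\|\beta_L\|\le C\rho^{L/2}.
\]
The eigenvalues of $\alpha_L$ at non-constant characters lie in $\overline{\Sigma_\omega}$ and have real part at least $c$.
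\end{lemma}

\begin{proof}
The upper bounds for the three operator norms follow from \eqref{eq:cea} with extensions by zero. The reduced form annihilates constants, so $\alpha_L1=\beta_L^t1=\beta_L1=\gamma_L1$.

Let $u$ be harmonic with $u_0=e_j\neq1$ and $u_L=0$. The corresponding eigenvalue of $\alpha_L$ is $\q[u]$. The edges between the levels $0$ and $1$ give
\[
\Re\q[u]\ge\tfrac14\|e_j(\cdot+1)-e_j(\cdot-1)\|^2=\sin^2(j\xi),
\]
which is positive since $J$ is odd.

For the lower bound take $j=1$. We have $Fe_1=b_-e_1$ and $F^te_1=b_+e_1$. Thus $u_n=x_ne_1$, where $x_0=1$, $x_L=0$ and
\[
(1+\rho)x_n=b_+x_{n-1}+\rho b_-x_{n+1}\qquad(0<n<L).
\]
By \eqref{eq:param} the characteristic roots are $g$ and $g/\eta$, where $\eta=\rho g^2b_-/b_+\in(0,1)$. Hence $x_n=g^n(1-\eta^{L-n})/(1-\eta^L)$. By \eqref{eq:ladder} we have $\beta_Le_1=\rho^{L-1}b_+x_{L-1}e_1$, and so $\|\beta_L\|\ge b_+(1-\eta)(\rho g)^{L-1}$.
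\end{proof}

Put $M_L=\|\beta_L\|^{-p'}$. Then $M_L\to\infty$, and by \eqref{eq:param}
\begin{equation}\label{eq:small}
M_L\rho^L\le C(\rho g^p)^{-(p'-1)L}\to0,\qquad M_L^{1/p}\|\beta_L\|=M_L^{1/p-1/p'}\to0 .
\end{equation}
We pass to a subsequence along which $\alpha_L\to\alpha$ and $M_L^{1/p'}\beta_L=\beta_L/\|\beta_L\|\to\beta$. By Lemma~\ref{lem:ladder} we have $\alpha1=\beta1=0$, and the other eigenvalues of $\alpha$ lie in $\overline{\Sigma_\omega}$ with real part at least $c$. Since $\|\beta\|=1$, there is a non-constant character $e_*$ with $|\beta e_*|=1$.

\begin{proof}[Proof of Proposition~\ref{prop:network}]
Let $E=Z^N$, with masses $J^{-N}$ and coordinate maps $\pi_k$. Join two points that differ only in the $k$-th coordinate by an edge of conductance $\lambda_kJ^{-N-1}$. The operator of this network is $B_0=\sum_k\lambda_k(1-\IE_k)$, where $\IE_k$ averages over the $k$-th coordinate. Testing with $|u|^{p-2}u$ and using \eqref{eq:twopoint} and \eqref{eq:angle} gives $\cM(B_0)\le\kappa^{-1}$. If $h$ has mean zero on $Z$, then $B_0(h\circ\pi_k)=\lambda_kh\circ\pi_k$.

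For each $k\le N$ take a ladder of length $L$, multiply its conductances by $\lambda_kM_L$, and attach it to $E$ as follows. The vertex $(L,z)$ is replaced by the $J^{N-1}$ points of $\pi_k^{-1}(z)$. Each edge that ended at $(L,z)$ is replaced by $J^{N-1}$ edges to these points, which share its conductance equally. Let $\Pi_ku(z)$ be the mean of $u$ over $\pi_k^{-1}(z)$. In the form of the ladder this operation replaces $u_L,\phi_L$ by $\Pi_ku,\Pi_k\phi$ and adds the term
\[
\lambda_kM_L\rho^{L-1}\langle u-(\Pi_ku)\circ\pi_k,\phi\rangle_{\L^2(E)} .
\]

Let $V'$ consist of $E$ and the levels $0$ of the $N$ ladders, and give each vertex of these levels the mass $M_L/J$. We multiply functions on these levels by $M_L^{1/p}$. This identifies $\ell^p(V',m)$, as a Banach lattice, with the $\ell^p$-sum of $\L^p(E)$ and $N$ copies of $\L^p(Z)$. In these coordinates the operator $B_L'$ of the reduced form maps $(u,w_1,\dots,w_N)$ to the vector with first component
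\[
B_0u+\sum_k\lambda_k\Big[\big(M_L\gamma_L\Pi_ku-M_L^{1/p'}\beta_Lw_k\big)\circ\pi_k+M_L\rho^{L-1}\big(u-(\Pi_ku)\circ\pi_k\big)\Big]
\]
and remaining components $\lambda_k(\alpha_Lw_k-M_L^{1/p}\beta_L^t\Pi_ku)$. For fixed $N$, Lemma~\ref{lem:ladder} and \eqref{eq:small} show that $B_L'$ converges in norm, along our subsequence, to the triangular operator
\[
B_\infty(u,w)=\Big(B_0u-\sum_k\lambda_k(\beta w_k)\circ\pi_k,\ \lambda_1\alpha w_1,\dots,\lambda_N\alpha w_N\Big).
\]

Since $\beta w_k$ has mean zero, $(u,w)=R_{B_\infty}(\lambda)(f,h)$ is given by
\[
w_k=\lambda(\lambda+\lambda_k\alpha)^{-1}h_k,\qquad u=R_{B_0}(\lambda)f+\sum_k\frac{\lambda_k}{\lambda+\lambda_k}(\beta w_k)\circ\pi_k .
\]
Expanding in characters and using $\beta1=0$, we obtain
\[
\|w_k\|_p\le C\|h_k\|_p,\qquad\|\beta w_k\|_p\le\frac{C|\lambda|}{|\lambda|+\lambda_k}\|h_k\|_p .
\]
As $\sum_k|\lambda|\lambda_k(|\lambda|+\lambda_k)^{-2}\le C$, it follows that $\cM(B_\infty)\le C$, independently of $N$.

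Now let $f^{(k)}$ be the vector with $h_k=e_*$ and all other components zero. These $N$ vectors have disjoint supports, so their square function has norm $N^{1/p}$. The first component of $R_{B_\infty}(\lambda_k)f^{(k)}$ has constant modulus $(2|1+\alpha_*|)^{-1}$, where $\alpha e_*=\alpha_*e_*$. Hence $\cR_N(B_\infty)\ge cN^{1/2-1/p}$.

By a Neumann series, $R_{B_L'}(\lambda)\to R_{B_\infty}(\lambda)$ uniformly for $\lambda\in\Sigma_\theta$ with $|\lambda|\ge1$. So both bounds hold for some $B_L'$, with adjusted constants. Finally, we subdivide each edge $e$ by a new vertex into two edges of conductance $2c_e$. This does not change the reduced form on $V'$, and it makes the network bipartite without multiple edges. Lemma~\ref{lem:massless} completes the proof.
\end{proof}

\section{From networks to domains}\label{sec:domains}

\subsection{The geometry}
Since $\tau<\tau_0$, we can fix $\psi\in\mathrm C_c^\infty((0,1))$ with $\int\psi=1$ and $0\le\tau\psi\le\tau_0$. Let $I$ be an open interval with $\operatorname{supp}\psi\subset I$ and $\overline I\subset(0,1)$. If the conductance $c_e$ of an edge is a positive multiple of $1+\ii\epsilon\tau$, where $\epsilon\in\{0,\pm1\}$, we put
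\[
a_e=\frac1{1-\ii\epsilon\tau\psi},\qquad s_e=c_e\int_0^1a_e^{-1}=c_e(1-\ii\epsilon\tau)>0 .
\]
Then $|a_e-1|\le\delta$ and $|\arg a_e|\le\omega$.

Consider the $N$-th network from Proposition~\ref{prop:network}. Label the vertices of each of its two classes by distinct integers in $\{1,\dots,n\}$. To the vertex $i$ of the first class and the vertex $j$ of the second class we assign the boxes
\begin{gather*}
(-H_i,0)\times(i,i+\tfrac12)\times(0,n+1)\times(0,1)^{d-3},\\
(1,1+H_j')\times(0,n+1)\times(j,j+\tfrac12)\times(0,1)^{d-3}.
\end{gather*}
The heights are chosen so that the volume of each box equals the mass of its vertex. Let $\ell>0$ be small. An edge $e$ between $i$ and $j$ is represented by the product of $(0,1)$ with the $(d-1)$-dimensional cube of measure $s_e\ell^2$ centred at $(i+\frac14,j+\frac14,\frac12,\dots,\frac12)$. On it we put $a(x)=a_e(x_1)$, and on the boxes we put $a=1$.

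We now dilate the whole picture, including the function $a$, by the factor $\ell$. We obtain boxes $K_v$ of volume $\ell^dm_v$ and \emph{tubes} $T_e$ of length $\ell$. The cross-section of $T_e$ has side length $h_e$ and measure $\sigma_e$, where
\begin{equation}\label{eq:sizes}
\sigma_e/\ell=s_e\ell^d,\qquad h_e/\ell=(s_e\ell^2)^{1/(d-1)} .
\end{equation}
Let $W_e\subset T_e$ be the part that corresponds to $x_1\in I$. The interior of the closure of the union of the boxes and tubes is the \emph{cluster} $Y=Y_N$. We require that its diameter is at most $2^{-N-3}$.

Choose a box of the first class with the largest height, and call it the \emph{foot}. Translate $Y$ so that the centre of the bottom face of the foot is $(1,2^{-N},0,\dots,0)$. Below this face we attach the \emph{stem} $P=P_N=(0,1)\times S_P$. Here $S_P$ is a cube centred at $(2^{-N},0,\dots,0)$, so small that the top of $P$ lies in the interior of the face and $|P|\le\ell^{d+2}$. The stem ends on the \emph{base} $K_0=(-1,0)\times(-1,1)^{d-1}$. On the base and the stems we put $a=1$.

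Let $\Omega_n$ be the interior of the closure of $K_0\cup\bigcup_{N\le n}(Y_N\cup P_N)$, and let $\Omega=\bigcup_n\Omega_n$. This set is bounded, open and connected. The function $a$ is smooth on $\Omega$ and satisfies $|a-1|\le\delta$. It equals $1$ outside the union $W$ of all the sets $W_e$. The numbers $\ell=\ell_N$ and the widths of the stems will be chosen in Section~\ref{sec:proof}.

\subsection{Energy estimates}
Let $O=\Omega_n$, let $f\in\L^p(O)$ and let $\lambda\in\Sigma_\theta$ with $|\lambda|\ge1$. Let $u\in\W^{1,2}(O)$ be the solution of
\begin{equation}\label{eq:weak}
\lambda\int_O(u-f)\overline\phi+\int_Oa\nabla u\cdot\overline{\nabla\phi}=0\qquad(\phi\in\W^{1,2}(O)).
\end{equation}
For $X\subset O$ we abbreviate
\[
\|u\|_X=\|u\|_{\L^p(X)},\qquad\cE(X)=\int_X|u|^{p-2}|\nabla u|^2 .
\]
Constants denoted by $C$ are independent of the networks, of the numbers $\ell_N$, of the stems and of $n$.

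\begin{lemma}\label{lem:tube}
For every tube we have $u\in\W^{1,p}(W_e)$ and
\[
\cE(W_e)\le C\|u\|_{T_e}^{p-1}\big(|\lambda|\|f\|_{T_e}+\ell^{-2}\|u\|_{T_e}\big).
\]
\end{lemma}

\begin{proof}
By scaling we may assume that $T_e$ has length $1$ and width $h\le1$; then $\lambda\in\Sigma_\theta$ is arbitrary. Repeated even reflection across the lateral faces extends $u$ to a solution of $\lambda u-\nabla\cdot a_e(x_1)\nabla u=\lambda f$ in $(0,1)\times\R^{d-1}$. The coefficient is one of three fixed smooth functions, and $|\arg a_e|+\theta<\pi$. By interior regularity $u\in\W^{2,p}_{\rm loc}$.

Let $Q=I\times(0,1)^{d-1}$ and $Q'=(0,1)\times(-1,2)^{d-1}$. The interior estimate for parameter-elliptic operators with smooth coefficients states that
\[
\|u\|_{\W^{2,p}(Q)}\le C\big(|\lambda|\|f\|_{Q'}+\|u\|_{Q'}\big),
\]
uniformly for $\lambda\in\Sigma_\theta$. It follows from the whole-space estimate \cite{Agm,DHP} by the cut-off argument of \cite[Thm.~9.11]{GT}, in which the commutators do not involve $\lambda$. We combine it with $\|\nabla u\|_Q^2\le C\|u\|_Q\|u\|_{\W^{2,p}(Q)}$. The set $Q$ contains at least $ch^{1-d}$ copies of $W_e$, and $Q'$ is covered by at most $Ch^{1-d}$ copies of $T_e$. Therefore
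\[
\|\nabla u\|_{W_e}^2\le C\|u\|_{T_e}\big(|\lambda|\|f\|_{T_e}+\|u\|_{T_e}\big),
\]
and H\"older's inequality gives the claim.
\end{proof}

As in \cite{CM,EHRT}, we now test the equation with a truncation of $|u|^{p-2}u$.

\begin{lemma}\label{lem:test}
We have $u\in\L^p(O)$ and $\cE(O)<\infty$. There is a constant $C_1$ such that
\[
\int_O\chi^2\big(|\lambda||u|^p+|u|^{p-2}|\nabla u|^2\big)\le C_1\Big(|\lambda|\int_O\chi^2|f|^p+\int_{W\cap O}\chi^2|u|^{p-2}|\nabla u|^2+\int_O|\nabla\chi|^2|u|^p\Big)
\]
for all $\chi\in\W^{1,\infty}(O)$ with $0\le\chi\le1$.
\end{lemma}

\begin{proof}
Let $u_j=\min\{|u|,j\}$ and take $\phi=\chi^2u_j^{p-2}u$ in \eqref{eq:weak}. By \eqref{eq:point}, the function $\nabla u\cdot\overline{\nabla(u_j^{p-2}u)}$ has values in $\overline{\Sigma_\omega}$. Its real part and its modulus are comparable to $u_j^{p-2}|\nabla u|^2$. Since $a=1$ off $W$, inequality \eqref{eq:angle} yields
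\[
\int_O\chi^2u_j^{p-2}\big(|\lambda||u|^2+|\nabla u|^2\big)\le C\int_Ou_j^{p-2}|u|\big(|\lambda|\chi^2|f|+\chi|\nabla\chi||\nabla u|\big)+C\int_{W\cap O}\chi^2u_j^{p-2}|\nabla u|^2 .
\]
For every $\eps>0$, Young's inequality gives $u_j^{p-2}|u||f|\le\eps u_j^{p-2}|u|^2+C_\eps|f|^p$. We absorb this term and the gradient in the mixed term, and let $j\to\infty$. This proves the inequality. For $\chi=1$ its right-hand side is finite by Lemma~\ref{lem:tube}.
\end{proof}

Next we consider a single cluster $Y\subset O$ with stem $P$ and network operator $B$. We write $[u]=(u_{K_v})_{v\in V}$ for the vector of mean values. For $y\in\IC^V$ let $\iota y$ be the function that equals $y_v$ on $K_v$ and vanishes elsewhere. Then $\|\iota y\|_Y=\ell^{d/p}\|y\|_{\ell^p(V,m)}$ and $\|\iota[f]\|_Y\le\|f\|_Y$.

Constants $\Gamma$ may depend on the network of $Y$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $\ell\to0$, at a rate that may depend on this network. Neither depends on $\ell$, the stem, the other clusters, $\lambda$ or $f$.

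\begin{lemma}\label{lem:cluster}
There is a number $\Lambda=\Lambda_N\ge2^{2N}$, depending only on the network, such that the following holds for all sufficiently small $\ell$.
\begin{enumerate}
\item[(a)] If $|\lambda|>\Lambda$, then
\[
C_1\cE(W\cap Y)\le\tfrac34\big(|\lambda|\|u\|_Y^p+\cE(Y)\big)+C|\lambda|\|f\|_Y^p .
\]
\item[(b)] If $1\le|\lambda|\le\Lambda$ and $D=\|u\|_{Y\cup P}+\|f\|_{Y\cup P}$, then
\[
\cE(Y)\le\Gamma D^p\qquad\text{and}\qquad\|u-\iota R_B(\lambda)[f]\|_Y\le o(1)D .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the boxes.} Put $v=|u|^{p/2-1}u\in\W^{1,2}(O)$. Let $K$ be a box of $Y$, and let $S\subset\partial K$ be an end of a tube $T_e$. By Jensen's inequality, \eqref{eq:mazur} and Poincar\'e's inequality,
\begin{equation}\label{eq:box1}
\|u-u_K\|_K^p\le C\int_K|v-v_K|^2\le\Gamma\ell^2\cE(K).
\end{equation}
The trace inequality $\|v-v_K\|_{\L^r(\partial K)}\le\Gamma\|\nabla v\|_{\L^2(K)}$ with $r=\frac{2(d-1)}{d-2}$ is invariant under dilations. Together with H\"older's inequality on $S$ it gives
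\[
|u_S-u_K|^p\le\frac C{\sigma_e}\int_S|v-v_K|^2+\frac C{|K|}\int_K|v-v_K|^2\le\Gamma h_e^{2-d}\cE(K).
\]
By \eqref{eq:sizes} we have $\ell^dh_e^{2-d}=s_e^{-1}h_e/\ell$, so
\begin{equation}\label{eq:box2}
\ell^d|u_S-u_K|^p\le o(1)\cE(K).
\end{equation}

\emph{Step 2: the tubes.} By Lemma~\ref{lem:tube} and Young's inequality,
\begin{equation}\label{eq:young}
C_1\cE(W_e)\le\tfrac14|\lambda|\|u\|_{T_e}^p+C|\lambda|\|f\|_{T_e}^p+C_2\ell^{-2}\|u\|_{T_e}^p .
\end{equation}
Suppose that $|\lambda|\ell^2\le4C_2$. Let $U$ and $\Psi$ be the means of $u$ and $f$ over the cross-sections of $T_e$, regarded as functions on $(0,\ell)$. Then $\lambda U-(aU')'=\lambda\Psi$. The boundary values of $U$ are the means $u_S$ and $u_{S'}$ over the two ends. We rescale to $(0,1)$, subtract the affine function with these boundary values, and use coercivity on $\W^{1,2}_0(0,1)$. This gives
\[
\|U\|_\infty\le C\big(|u_S|+|u_{S'}|+|\lambda|\ell^2(\sigma_e\ell)^{-1/p}\|f\|_{T_e}\big).
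\]
By \eqref{eq:mazur} and Poincar\'e's inequality on the cross-sections, $\|u-U\|_{T_e}^p\le Ch_e^2\cE(T_e)$. Hence
\[
\ell^{-2}\|u\|_{T_e}^p\le Cs_e\ell^d\big(|u_S|^p+|u_{S'}|^p\big)+C|\lambda|\|f\|_{T_e}^p+C(h_e/\ell)^2\cE(T_e).
\]
We sum over the edges and use \eqref{eq:box2} and $\ell^d|u_K|^p\le\Gamma\|u\|_K^p$ to obtain
\begin{equation}\label{eq:tubes}
\ell^{-2}\sum_e\|u\|_{T_e}^p\le\Gamma\|u\|_Y^p+C|\lambda|\|f\|_Y^p+o(1)\cE(Y)\qquad\text{if }|\lambda|\ell^2\le4C_2 .
\end{equation}
If instead $|\lambda|\ell^2>4C_2$, then the last term of \eqref{eq:young} is bounded by the first term on its right-hand side. In both cases we find, for small $\ell$,
\begin{equation}\label{eq:bad}
C_1\cE(W\cap Y)\le\tfrac12\big(|\lambda|\|u\|_Y^p+\cE(Y)\big)+C|\lambda|\|f\|_Y^p+\Gamma_0\|u\|_Y^p ,
\end{equation}
where $\Gamma_0$ depends only on the network. This proves (a) with $\Lambda=\max\{4\Gamma_0,2^{2N}\}$.

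\emph{Step 3: bounded frequencies.} Let $1\le|\lambda|\le\Lambda$ and assume that $\Lambda\ell^2\le4C_2$. We apply Lemma~\ref{lem:test} with $\chi=1$ on $Y$, $\chi=x_1$ on $P$ and $\chi=0$ elsewhere. In view of \eqref{eq:bad} we obtain $\cE(Y)\le\Gamma D^p$. Now \eqref{eq:box1}, \eqref{eq:tubes} and \eqref{eq:box2} give
\begin{equation}\label{eq:close}
\|u-\iota[u]\|_Y\le o(1)D,\qquad|u_S-u_K|\le o(1)\ell^{-d/p}D .
\end{equation}

Let $y\in\IC^V$ with $\max_v|y_v|\le1$. We define a test function $\phi$ with $|\phi|\le C$ as follows. On $K_v$ it equals $y_v$. On a tube it is the function of $x_1$ that connects the two adjacent values and for which $a\overline{\partial_1\phi}$ is constant. On $P$ it equals $\chi_0(x_1)$ times its value on the foot, where $\chi_0$ is a fixed smooth function that vanishes near $0$ and equals $1$ near $1$. Elsewhere $\phi=0$.

Let $T_e$ run from $S\subset\partial K_v$ to $S'\subset\partial K_w$. By \eqref{eq:sizes} and the definition of $s_e$,
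\[
\int_{T_e}a\nabla u\cdot\overline{\nabla\phi}=\ell^dc_e(u_{S'}-u_S)\overline{(y_w-y_v)} .
\]
By \eqref{eq:close}, replacing $u_S,u_{S'}$ with $u_{K_v},u_{K_w}$ causes an error of at most $o(1)\ell^{d/p'}D$. On the stem we integrate by parts: $\int_P\partial_1u\,\chi_0'=-\int_Pu\chi_0''$. The stem and the tubes have total volume at most $\Gamma\ell^{d+2}$. By H\"older's inequality, this term and the terms of order zero on the stem and the tubes are also bounded by $o(1)\ell^{d/p'}D$. Dividing \eqref{eq:weak} by $\ell^d$, we arrive at
\[
\Big|\lambda\sum_vm_v(u_{K_v}-f_{K_v})\overline{y_v}+\q\big[[u],y\big]\Big|\le o(1)\ell^{-d/p}D .
\]
Thus $\|(\lambda+B)[u]-\lambda[f]\|_{\ell^p(V,m)}\le o(1)\ell^{-d/p}D$. Since $\|(\lambda+B)^{-1}\|\le C_0$, this and \eqref{eq:close} prove (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We first treat $p>2$. Let $\eps\in(0,1)$ be a small number, to be fixed below independently of $N$. For each $N$ we make three successive choices.

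First, we choose $\ell_N$ so small that the requirements of the construction are met and Lemma~\ref{lem:cluster} holds with $o(1)\le\eps/N$.

Second, we choose a Lipschitz function $\zeta_N$ on the foot $K$ of $Y_N$ with $0\le\zeta_N\le1$. It equals $1$ near the centre of the bottom face and vanishes near the top face. Using a logarithmic cut-off we can make $\|\nabla\zeta_N\|_{\L^d(K)}$ as small as we wish. By the inequalities of H\"older and Sobolev,
\[
\int_K|\nabla\zeta_N|^2|u|^p\le C_K\|\nabla\zeta_N\|_{\L^d(K)}^2\big(\|u\|_K^p+\cE(K)\big),
\]
where $C_K$ depends only on the box $K$. Write $D_N$ for the quantity $D$ in Lemma~\ref{lem:cluster}(b). By that lemma we can arrange, independently of the stem, that
\begin{equation}\label{eq:cutoff}
\int_K|\nabla\zeta_N|^2|u|^p\le\eps D_N^p\qquad\text{whenever }1\le|\lambda|\le\Lambda_N .
\end{equation}

Third, we choose the stem so thin that $\zeta_N=1$ on its top.

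\smallskip
\emph{The resolvent estimate on $\Omega_n$.} Let $u$ solve \eqref{eq:weak} on $O=\Omega_n$. Call an index $N\le n$ \emph{slow} if $|\lambda|\le\Lambda_N$, and let $Y_s$ be the union of the slow clusters. Put $\chi=1$ on $O\setminus Y_s$, $\chi=\zeta_N$ on the foot of each slow cluster, and $\chi=0$ on the rest of $Y_s$. We apply Lemma~\ref{lem:test} with this function. On the clusters that are not slow, the integral over $W$ is absorbed by Lemma~\ref{lem:cluster}(a). On the slow ones $\chi$ vanishes on $W$. Using \eqref{eq:cutoff} and $|\lambda|\ge1$, we obtain
\[
\|u\|_{O\setminus Y_s}^p\le C\|f\|_O^p+C\eps\sum_{N\text{ slow}}D_N^p .
\]
For slow $N$, Lemma~\ref{lem:cluster}(b) and $\cM(B)\le C_0$ give $\|u\|_{Y_N}\le C_0\|f\|_{Y_N}+\eps D_N$. The sets $Y_N\cup P_N$ are disjoint, so
\[
\|u\|_O^p\le C\|f\|_O^p+C\eps\|u\|_O^p .
\]
Here $C$ is independent of $\eps$, and $\|u\|_O$ is finite. We fix $\eps$ with $C\eps\le\frac12$ and conclude that
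\begin{equation}\label{eq:final1}
\|u\|_O\le C\|f\|_O .
\end{equation}
Let $B_N$ and $\iota_N$ belong to the $N$-th cluster. By Lemma~\ref{lem:cluster}(b) and \eqref{eq:final1} we also have
\begin{equation}\label{eq:final2}
\|u-\iota_NR_{B_N}(\lambda)[f]\|_{Y_N}\le\frac CN\|f\|_O\qquad(N\le n,\ 1\le|\lambda|\le2^{2N}).
\end{equation}

\emph{Passage to $\Omega$.} Let $f\in\L^p(\Omega)$ and let $u_n$ solve \eqref{eq:weak} on $\Omega_n$. Extended by zero, $u_n$ and $\nabla u_n$ are bounded in $\L^2(\Omega)$. The sets $\Omega_n$ increase to $\Omega$, so every weak limit is of the form $(u,\nabla u)$ with $u\in\W^{1,2}(\Omega)$. Every $\phi\in\W^{1,2}(\Omega)$ restricts to a test function on $\Omega_n$, and therefore $u=\lambda(\lambda+A_2)^{-1}f$. By weak lower semicontinuity, \eqref{eq:final1} and \eqref{eq:final2} hold with $O=\Omega$.

Hence the part of $A_2$ in $\L^p(\Omega)$ satisfies a sectorial resolvent estimate for all $\lambda\in\Sigma_\theta$ with $|\lambda|\ge1$. It is densely defined because $\L^p(\Omega)$ is reflexive. As $\theta>\frac\pi2$, this proves (a).

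\smallskip
\emph{Failure of $\cR$-boundedness.} Choose $y_1,\dots,y_N\in\ell^p(V,m)$ that realise $\cR_N(B_N)$. Put $f_k=\iota_Ny_k$ and normalise so that $\|(\sum_k|f_k|^2)^{1/2}\|_p=1$. Then $[f_k]=y_k$ and $\|f_k\|_p\le1$. By \eqref{eq:final2} and Proposition~\ref{prop:network},
\[
\Big\|\Big(\sum_{k=1}^N|\lambda_k(\lambda_k+A_p)^{-1}f_k|^2\Big)^{1/2}\Big\|_p\ge c_0N^{1/2-1/p}-C .
\]
Since $\lambda_k\ge2^N$, letting $N\to\infty$ proves (b).

\smallskip
\emph{The case $p<2$.} The number $2\sqrt{p-1}/p$ does not change if $p$ is replaced by $p'$. We take the pair $(\Omega,a)$ constructed for $p'$. Since $A_2^*u=\overline{A_2\overline u}$, the operator $A_2^*$ has properties (a) and (b) on $\L^{p'}(\Omega)$. By duality $A_2$ has them on $\L^p(\Omega)$. \qed

\begin{rem}
In \cite{EHRT} the Neumann form domain is the closure of $\mathrm C_c^\infty(\R^d)|_\Omega$ in $\W^{1,2}(\Omega)$. For our domain this is all of $\W^{1,2}(\Omega)$. Indeed, $\Omega$ is locally a Lipschitz domain away from the segment $[0,1]\times\{0\}$. This segment has capacity zero since $d\ge3$, so bounded functions that vanish near it are dense.
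\end{rem}

\section{Contraction semigroups without maximal regularity}\label{sec:contr}

Let $p>2$. We construct contractions on finite probability spaces whose semigroups are uniformly analytic on $\L^p$ but not on $\L^2$. Independent copies then make the $\L^2$-norm visible in the square function \eqref{eq:R}. The main point is to obtain norm exactly one on $\L^p$. For this we use the following inequality, where
\[
\Phi(s)=\frac{2}{p(p-1)}\big(|1+s|^p-1-ps\big),\qquad\Phi_2(k,x)=\tfrac12\big(\Phi(k+x)+\Phi(k-x)\big).
\]

\begin{lemma}\label{lem:storage}
There are $\vartheta\in(0,1)$, $b_0\ge1$ and a function $V\colon\R\to[0,\infty)$ with $V(0)=0$ such that
\[
\Phi_2(0,y)+b^2V\Big(\frac{(1-\vartheta)y+\vartheta x}b\Big)\le V(y)+\Phi_2(k,x)
\]
for all $b\ge b_0$ and $k,x,y\in\R$.
\end{lemma}

\begin{proof}
Let $r=\min\{p,3\}$ and $G(s)=|s|^r+|s|^p$. By Taylor's formula and strict convexity there are $c_1\in(0,1)$ and $C_3>0$ with
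\[
\Phi(s)\ge c_1(s^2+G(s)),\qquad|\Phi(s)-s^2|\le C_3G(s).
\]
Since $G$ is even and convex, $\Phi_2(k,x)\ge c_1(k^2+x^2+G(x))$. In particular $\Phi_2(k,x)\ge x^2$ if $c_1k^2\ge x^2$. For the remaining $k$, the second inequality gives $\Phi_2(k,x)\ge x^2-CG(x)$. Therefore
\[
x^2-\Phi_2(k,x)+c_1G(x)\le\min\{(1-c_1)x^2,\,CG(x)\}.
\]

Choose $\vartheta$ with $(1-\vartheta)^3\ge1-c_1$. If $|y|\le\vartheta|x|$, then $(1-c_1)x^2\le(1-\vartheta)(x-y)^2$. Otherwise $G(x)\le\vartheta^{-p}G(y)$. Thus in all cases
\begin{equation}\label{eq:st}
x^2-(1-\vartheta)(x-y)^2+c_1G(x)\le\Phi_2(k,x)+C_4G(y).
\end{equation}
Let $C_5=c_1+C_3+C_4$ and $V(y)=y^2/\vartheta+C_5G(y)$, and choose $b_0\ge1$ with $C_5b_0^{2-r}\le c_1$. For $y'=(1-\vartheta)y+\vartheta x$ we have $G(y')\le G(x)+G(y)$ and
\[
y'^2/\vartheta=y^2/\vartheta-y^2+x^2-(1-\vartheta)(x-y)^2 .
\]
Hence, by \eqref{eq:st},
\[
b^2V(y'/b)\le y'^2/\vartheta+c_1G(y')\le y^2/\vartheta-y^2+\Phi_2(k,x)+(c_1+C_4)G(y).
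\]
It remains to add the inequality $\Phi_2(0,y)\le y^2+C_3G(y)$.
\end{proof}

For $N\ge1$ put $b=b_0+N$. Let $\Xi_N=\{0,\dots,N\}\times\{-1,1\}$ carry the probability measure that gives $(n,\epsilon)$ a mass proportional to $b^{2n}$. Denote its expectation by $\IE$. Every function on $\Xi_N$ has the form $h(n,\epsilon)=k_n+\epsilon x_n$. We define
\[
(T_Nh)(n,\epsilon)=\epsilon y_n,\qquad y_n=\sum_{j=1}^n\vartheta(1-\vartheta)^{j-1}b^{-j}x_{n-j},\qquad B_N=1-\IE-T_N .
\]
The operator $T_N$ is nilpotent, and $\IE T_N=T_N\IE=0$.

\begin{lemma}\label{lem:block}
\begin{enumerate}
\item[(a)] The operator $\IE+T_N$ is a contraction on $\L^p(\Xi_N)$, and $\|T_N\|_{p\to p}\le b^{2/p-1}$.
\item[(b)] Let $t_N=N^{-1/4}/\vartheta$. There is a function $h_N$ with $\|h_N\|_2=1$ and $\|(B_N-\ii t_N)h_N\|_2\le CN^{-1/2}$, where $C$ depends only on $\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
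(a) A real operator has the same norm on real and on complex $\L^p$. By homogeneity and density it suffices to consider functions $1+h$ with $h$ real and $\IE h=0$. Such a function is mapped to $1+T_Nh$, so we have to show that $\IE\Phi(T_Nh)\le\IE\Phi(h)$. This means
\[
\sum_{n=0}^Nb^{2n}\Phi_2(0,y_n)\le\sum_{n=0}^Nb^{2n}\Phi_2(k_n,x_n).
\]
We have $y_0=0$ and $y_{n+1}=((1-\vartheta)y_n+\vartheta x_n)/b$, where the formula for $y_n$ is also used for $n=N+1$. Apply Lemma~\ref{lem:storage} to $(k_n,x_n,y_n)$, multiply by $b^{2n}$ and sum over $n$. The terms with $V$ telescope, and the inequality follows.

Taking the odd part of $h$ is a contraction, and the shift by $j$ has norm at most $b^{2j/p}$ on $\ell^p$ with weight $b^{2n}$. This gives the bound for $T_N$.

(b) Let $s=N^{-1/4}$, $k_n=0$ and $x_n=b^{-n}\e^{\ii ns}$. Each of the $N+1$ levels contributes equally to $\|h\|_2^2$. Moreover,
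\[
y_n=x_n\sum_{j=1}^n\vartheta(1-\vartheta)^{j-1}\e^{-\ii js}=x_n\Big(1-\frac{\ii s}\vartheta+O(s^2)+O\big((1-\vartheta)^n\big)\Big).
\]
Hence $\|(B_N-\ii t_N)h\|_2\le C(s^2+N^{-1/2})\|h\|_2$, and we normalise $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contr}]
We first treat $p>2$. Put $w_N=(B_N-\ii t_N)h_N$. By the law of large numbers and bounded convergence, we can choose $n_N\in\mathbb N$ such that for independent points $X_1,\dots,X_{n_N}$ of $\Xi_N$
\begin{equation}\label{eq:lln}
\Big\|\Big(\frac1{n_N}\sum_{k=1}^{n_N}|w_N(X_k)|^2\Big)^{1/2}\Big\|_p+n_N^{-1/2}\|h_N\|_p\le\|w_N\|_2+N^{-1/2}.
\end{equation}
Partition $\{1,2,\dots\}$ into consecutive blocks $I_N$ of length $n_N$, and write $N(k)=N$ for $k\in I_N$. Let $\Xi=\prod_k\Xi_{N(k)}$, with coordinates $X_k$. This is a standard probability space without atoms, so $\L^p(\Xi)$ is isometric to $\L^p(0,1)$. On functions of finitely many coordinates we define
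\[
S(z)=\bigotimes_k\exp(-z2^kB_{N(k)}) .
\]
This makes sense because $B_N1=0$. By Fubini's theorem the norm of $S(z)$ is at most the product of the norms of the factors. By Lemma~\ref{lem:block}(a), $S(t)$ is therefore a contraction for $t\ge0$.

Let $\varphi<\frac\pi2$ and $z\in\Sigma_\varphi$. We have $\e^{-zB_N}=\IE+\e^{-z}\e^{zT_N}(1-\IE)$. Since $T_N$ is nilpotent, each factor of $S(z)$ is bounded on $\Sigma_\varphi$. For all but finitely many $N$ we have $\|T_N\|\le\frac12\cos\varphi$, and then
\[
\|\e^{-zB_N}\|\le\min\big\{\e^{2|z|},\ 1+2\e^{-|z|\cos(\varphi)/2}\big\}.
\]
We use the first bound for the factors with $2^k|z|\le1$ and the second for the others. This shows that $S$ is bounded on $\Sigma_\varphi$. On functions of finitely many coordinates $S$ is an entire semigroup, and these functions are dense. So $S$ extends to a bounded analytic $C_0$-semigroup on each $\Sigma_\varphi$. Its generator $-A$ satisfies
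\[
A(h(X_k))=2^k(B_{N(k)}h)(X_k).
\]

Suppose that $\{z(z+1+A)^{-1}:\Re z\ge0\}$ is $\cR$-bounded. For $k\in I_N$ put $z_k=-\ii2^kt_N$ and $u_k=2^{-k}h_N(X_k)$. Then
\[
|z_ku_k|=t_N|h_N(X_k)|,\qquad(z_k+1+A)u_k=w_N(X_k)+2^{-k}h_N(X_k).
\]
We apply \eqref{eq:R} and divide by $n_N^{1/2}$. On the left we use $\|\cdot\|_2\le\|\cdot\|_p$, and on the right we use $\sum_k2^{-k}\le1$ and \eqref{eq:lln}. The result is
\[
N^{-1/4}/\vartheta=t_N\le C\big(\|w_N\|_2+N^{-1/2}\big)\le C'N^{-1/2},
\]
which is false for large $N$. By Proposition~\ref{prop:criterion}(a) with $\nu=1$, the operator $A$ does not have maximal regularity on any interval.

For $p<2$ we take the adjoint of the semigroup constructed on $\L^{p'}$. Contractivity, bounded analyticity and the failure of $\cR$-boundedness all pass to the adjoint.
\end{proof}

\end{document}
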